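\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Main Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pes}{\mathcal{P}}
\newcommand{\Fam}{\mathcal{H}}
\newcommand{\Cone}{\mathcal{C}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }

\title{Ergodicity on the Pesin Set without Conjugate Points}
\author{Claude}
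\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian manifold without conjugate points whose fundamental group is not wide (for instance, hyperbolic or acylindrically hyperbolic).
We show that the Liouville measure has at most one ergodic component with nonzero Lyapunov exponents.
More precisely, if the Pesin set of the geodesic flow has positive measure, then it has positive measure in every nonempty open set, and the flow on it is Bernoulli.
We assume neither visibility nor any continuity of horospheres or Green bundles.
It follows that the same conclusion holds for every closed manifold without conjugate points of dimension two or three.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, $C^\infty$ Riemannian manifold of dimension $n \ge 2$.
Write $g^t$ for the geodesic flow on the unit tangent bundle $SM$, and $\mu$ for the Liouville probability measure.
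The \emph{Pesin set} $\Pes \subseteq SM$ consists of the Lyapunov regular vectors whose only zero Lyapunov exponent is the one in the flow direction.
By a general theorem of Pesin \cite{pesin-exponents}, $\Pes$ is, up to a null set, a union of countably many ergodic components of positive measure.

The general theory says nothing more about the number of these components.
Under suitable convexity assumptions, however, there is just one.

\begin{introtheorem}[Pesin \cite{pesin-focal}, Ballmann and Brin \cite{bb}, Burns \cite{burns83}] \label{classical}
Assume either that $M$ has no focal points and satisfies the uniform visibility axiom, or that $M$ has nonpositive curvature and rank one.
Then $\Pes$ agrees with an open dense set up to a null set, and the geodesic flow on $\Pes$ is ergodic, and in fact Bernoulli.
\end{introtheorem}

\begin{remark}
The uniform visibility axiom is due to Eberlein, who used it to prove that the geodesic flow is topologically transitive \cite{eberlein}.
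Whether $\Pes$ has full measure is a separate question, which we do not address; see \cite{liu-liu} for recent work in nonpositive curvature.
\end{remark}

The subject of this paper is whether the flow on $\Pes$ remains ergodic when $M$ is only assumed to have no conjugate points.
This is the setting in which Pesin constructed horospheres in \cite{pesin-focal}.
To use them he imposed a continuity hypothesis, the \emph{axiom of asymptoticity}.
The reason is that the proof of Theorem~\ref{classical} has two parts: the horospheres form continuous foliations, which makes each ergodic component essentially open, and then topological transitivity leaves room for only one component.
The local ergodic theorem of Katok and Burns \cite{kb} likewise calls for a continuous invariant family of cones, and the recent results of Wu \cite{wu} on the Liouville measure assume continuous Green bundles or bounded asymptote.

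These tools are not available in general.
Even on a closed surface without conjugate points the Green bundles can be discontinuous \cite{bbb}, and the flat strip theorem can fail \cite{burns92}.
In higher dimensions, the question whether two geodesic rays from one point must diverge appears in the problem list \cite[Section 7]{bm}.
Thus one cannot take visibility for granted, even when $M$ also carries a metric of negative curvature.

We will replace all these hypotheses on the metric by one mild hypothesis on the fundamental group.
Following Dru\c{t}u and Sapir \cite{ds}, call a finitely generated group \emph{wide} if none of its asymptotic cones has a cut point.

\begin{maintheorem}
Let $M$ be a closed $C^\infty$ Riemannian manifold without conjugate points.
Assume that $\pi_1(M)$ is not wide.
If $\mu(\Pes) > 0$, then the geodesic flow on $\Pes$ is ergodic, and in fact Bernoulli.
Moreover, $\Pes$ then meets every nonempty open subset of $SM$ in a set of positive measure.
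\end{maintheorem}

In particular, on such a manifold the geodesic flow is Bernoulli on all of $SM$ as soon as its exponents are nonzero almost everywhere, and it is topologically mixing as soon as $\mu(\Pes) > 0$.

A group which contains a Morse element is not wide \cite{dms}.
So the Main Theorem applies whenever $\pi_1(M)$ is hyperbolic, or more generally acylindrically hyperbolic \cite{sisto}.
For example, it applies to every metric without conjugate points on a manifold that admits a metric of negative curvature, or a rank one metric of nonpositive curvature.

Part of the argument needs no hypothesis on $\pi_1(M)$.
We prove (Theorem~\ref{complete}) that on \emph{every} closed manifold without conjugate points, the stable manifold of almost every $v \in \Pes$ is the entire stable horosphere of $v$.
In Section~\ref{sec:application} we use this to dispose of the wide groups in low dimensions, with the following result.

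\begin{maincorollary}
Let $M$ be a closed $C^\infty$ Riemannian manifold without conjugate points, of dimension two or three.
Then either $\mu(\Pes) = 0$, or $\mu|_\Pes$ has full support and the geodesic flow on $\Pes$ is Bernoulli.
\end{maincorollary}

We note that in dimension three this class of manifolds is strictly larger than the class admitting nonpositive curvature, by the recent example in \cite{openai}.

Our proof is a version of the Hopf argument which bypasses local ergodicity.
Given two ergodic components, we produce geodesics running from one to the other, and we show that their existence forces the components to coincide.
The geodesics come from the Capture Lemma of Section~\ref{sec:capture}, which turns an estimate with error $o(T)$ into an exact intersection of invariant manifolds.
An estimate of this kind is just what a cut point in an asymptotic cone provides.
We have no control on the transversality of the intersections.
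For surface diffeomorphisms this difficulty is met by versions of Sard's theorem, due to Rodriguez Hertz, Rodriguez Hertz, Tahzibi, and Ures \cite{hhtu-srb} and to Buzzi, Crovisier, and Sarig \cite{bcs}.
Here we show instead, in Section~\ref{sec:tangency}, that transversality is not needed.

We end with two limitations.
We do not claim that $\Pes$ is open up to a null set, as it is in Theorem~\ref{classical}.
And in dimensions four and higher we do not know whether the hypothesis on $\pi_1(M)$ can be dropped, although we know of no example in which $\pi_1(M)$ is wide and $\mu(\Pes) > 0$.

\section{Preliminaries}

From now on $M$ has no conjugate points.
Let $X$ be its universal cover, $\Gamma$ the deck group, and $\pi \colon SX \to X$ the footpoint projection.
Both $SM$ and $SX$ carry the Sasaki metric.
For $v \in SX$, write $c_v(t) = \pi g^t v$.
Each exponential map of $X$ is a diffeomorphism, so every geodesic in $X$ is minimizing.
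We use the same letter for a subset of $SM$ and for its preimage in $SX$.

\subsection{Busemann functions}

For $y \in X$ put $d_y = d(y, \cdot)$.
The \emph{Busemann function} of $v \in SX$ is
\[ b_v(x) = \lim_{t \to \infty} \big( d(x, c_v(t)) - t \big). \]
The expression in parentheses is nonincreasing in $t$, and converges uniformly on compact sets.
Let $\Fam$ be the family of all the functions $d_y$ and $b_v$.

There is a constant $\kappa$ such that $\|\Hess d_y\| \le \kappa$ outside the ball $B(y,1)$, for every $y$.
Indeed, the upper bound on $\Hess d_y$ comes from the lower curvature bound.
For the lower bound at $x$, extend the segment from $y$ to $x$ by one unit to a point $y'$, and note that $d_y + d_{y'}$ has a minimum at $x$.
Consequently each $b_v$ is $C^1$, and $\nabla b_v$ is a Lipschitz unit vector field whose integral curves are geodesics.
We also obtain the following.

\begin{lemma} \label{C1}
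Let $h_k \in \Fam$ and $a_k \in \R$.
If $h_k - a_k$ converges locally uniformly to a function $h$ which is not bounded below, then $\nabla h_k \to \nabla h$ locally uniformly.
\end{lemma}

\begin{proof}
No subsequence consists of functions $d_{y_k}$ with $(y_k)$ bounded, since then $h$ would be bounded below.
So on each ball the gradients are eventually $\kappa$-Lipschitz, and the Arzel\`a--Ascoli theorem applies.
\end{proof}

\subsection{Pesin theory}

For $v$ in $SM$ or $SX$, let $W^s(v)$ be the set of vectors $w$ such that $d(g^t v, g^t w) \to 0$ exponentially as $t \to +\infty$.
Define $W^u(v)$ in the same way using $t \to -\infty$, and put $W^{cs}(v) = \bigcup_t g^t W^s(v)$.
We collect the facts we need; a general reference is \cite{bp}.
We discard an invariant null set from $\Pes$ where necessary.

\begin{enumerate}
\item[(P1)]
$\Pes$ is a countable disjoint union of invariant Borel sets of positive measure on each of which the flow is ergodic \cite{pesin-exponents}.
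We call these sets the \emph{components}.
For a component $\Lambda$, let $\mu_\Lambda$ be the normalized restriction of $\mu$ to $\Lambda$.
Since $g^t$ is a contact flow, it is Bernoulli with respect to $\mu_\Lambda$ \cite[Theorem 3.6]{kb}; see also \cite{ow}.

\item[(P2)]
For $v \in \Pes$, the sets $W^s(v)$ and $W^u(v)$ are injectively immersed $C^1$ copies of $\R^{n-1}$, tangent at $v$ to the Oseledets spaces $E^s(v)$ and $E^u(v)$.
Orbits in these leaves approach each other exponentially in the leafwise distance.
In particular, the leaves in $SX$ are the connected lifts of the leaves in $SM$.

\item[(P3)]
For each component $\Lambda$ there is a measurable partition $\zeta$ of $(SM, \mu_\Lambda)$ with the following properties, for $\mu_\Lambda$-almost every $v$.
The atom $\zeta(v)$ lies in $W^s(v)$, and its interior $\zeta^\circ(v)$ in the leaf contains $v$.
The conditional measure $\mu_v$ on $\zeta(v)$ has a positive, leafwise continuous density with respect to the volume of the leaf.
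Finally,
\[ W^s(v) = \bigcup_{k \in \N} g^{-k} \zeta^\circ(g^k v). \]
The partition is due to Ledrappier and Strelcyn \cite{ls}, and the last property follows from Poincar\'e recurrence.
The statement on densities is \cite[Corollary 6.1.4]{ly}, applied to the diffeomorphism $g^{-1}$ and the absolutely continuous measure $\mu_\Lambda$.
\end{enumerate}

The flip $v \mapsto -v$ preserves $\mu$, permutes the components, and interchanges stable and unstable leaves.
The next lemma is well known (compare \cite{hhtu-criteria}).

\begin{lemma} \label{leafwise null}
Let $\Lambda$ be a component, and let $\mu_\Lambda(N) = 0$.
Then for almost every $v \in \Lambda$, the set $N$ has volume zero in $W^s(v)$ and in $W^u(v)$.
\end{lemma}

\begin{proof}
For almost every $v$ and all $k \in \N$ we have $\mu_{g^k v}(g^k N) = 0$.
Since the densities are positive, $g^k N$ has volume zero in $\zeta^\circ(g^k v)$.
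Now use the last part of (P3).
For $W^u$, apply the flip.
\end{proof}

Fix a point $o \in X$ and a bounded Borel set $F \subset X$ which meets each $\Gamma$-orbit exactly once and has $\vol(\partial F) = 0$.
Then $SF = \pi^{-1}(F)$ projects bijectively onto $SM$.
Write $m_\Lambda$ for the probability measure on $SF$ that corresponds to $\mu_\Lambda$.

\section{Stable manifolds and horospheres}

The first lemma of this section goes back to Pesin \cite{pesin-focal}; see also \cite{fm}.
We include the short proof, since no continuity hypothesis may be used.

\begin{lemma} \label{local horosphere}
Let $v \in SX$ lie in $\Pes$.
The map $(w,t) \mapsto c_w(t)$ is a homeomorphism from $W^s(v) \times \R$ onto an open set $\Omega^s(v) \subseteq X$, and
\[ b_v(c_w(t)) = -t, \qquad g^t w = -\nabla b_v(c_w(t)) \qquad \text{for } w \in W^s(v). \]
Likewise it is a homeomorphism from $W^u(v) \times \R$ onto an open set $\Omega^u(v)$, and
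\[ b_{-v}(c_w(t)) = t, \qquad g^t w = \nabla b_{-v}(c_w(t)) \qquad \text{for } w \in W^u(v). \]
\end{lemma}

\begin{proof}
If $w \in W^s(v)$ then $d(c_v(t), c_w(t)) \to 0$, so $b_w = b_v$.
This gives the first two formulas.
They show that $c_w(t)$ determines $t$ and $w$.
So our map is a continuous injection between $n$-manifolds, and invariance of domain applies.
The unstable case is symmetric.
\end{proof}

Thus $W^{cs}(v)$ is the graph of $-\nabla b_v$ over $\Omega^s(v)$.

\begin{definition}
We say that $u \in SX$ \emph{captures} a function $h \in \Fam$ if there is a point $p \in X$ with $d(p, \pi u) \le 1$ at which $h$ is differentiable and $\nabla h(p) \in W^{cs}(u)$.
\end{definition}

\begin{lemma} \label{trap}
Let $u \in SX$ lie in $\Pes$.
There are a compact set $D \subset \Omega^u(u)$ and an $\epsilon > 0$ such that $u$ captures every $h \in \Fam$ which is $C^1$ near $D$ and satisfies $|\nabla h - \nabla b_{-u}| < \epsilon$ on $D$.
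\end{lemma}

\begin{proof}
The function $f = b_u + b_{-u}$ is nonnegative, and vanishes along $c_u$.
We claim it has no other zeros near $\pi u$.
Let $f(p_j) = 0$ and $p_j \to \pi u$.
Then $\nabla f(p_j) = 0$.
Put $t_j = b_{-u}(p_j) = -b_u(p_j)$ and $w_j = g^{-t_j} \nabla b_{-u}(p_j)$.
By Lemma~\ref{local horosphere}, $w_j$ eventually lies in $W^s(u) \cap W^u(u)$, and $w_j \to u$ in both leaves.
Since $E^s(u) \cap E^u(u) = 0$, we get $w_j = u$ for large $j$.
This proves the claim.

Let $D$ be the exponential image of a small closed ball about $0$ in $u^\perp$.
We take it so small that $D \subset \Omega^s(u) \cap \Omega^u(u) \cap B(\pi u, 1)$, that $f > 0$ on $\partial D$, and that the fields $\nabla b_{-u}$ and $-\nabla b_u$ both cross $D$ transversely in the direction of $u$.
If $\epsilon$ is small, then $\nabla h$ also crosses $D$ in this direction, and the oscillation of $h - b_{-u}$ on $D$ is less than $\min_{\partial D} f$.
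Hence the restriction of $h + b_u$ to $D$ has its minimum at an interior point $p$.
The unit vectors $\nabla h(p)$ and $-\nabla b_u(p)$ have the same component tangent to $D$, and they point to the same side of $D$.
So they are equal, and $\nabla h(p) \in W^{cs}(u)$.
\end{proof}

\section{The Capture Lemma} \label{sec:capture}

Throughout this section $\Lambda$ is a component and $m = m_\Lambda$.
For $h \in \Fam$, $u \in SX$, and $L > 0$, put
\[ e_L(h,u) = 2L - h(c_u(L)) + h(c_u(-L)). \]
This number is nonnegative and nondecreasing in $L$.
It measures the failure of $h$ to increase at unit speed along $c_u$.
Along a single geodesic, smallness of $e_L$ says little about $h$.
But if $e_L$ is small along most geodesics, then it is small along most geodesics of a typical unstable leaf, and this determines $h$ on an open set.

\begin{lemma}[Capture Lemma] \label{capture}
Let $\tau_k \to \infty$.
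For each $k$, let $\Fam_k$ be either a single function in $\Fam$, or the family of all $d_y$ with $y$ in some closed ball.
Assume that for every $L \in \N$,
\[ \sup_{h \in \Fam_k} e_L(h, g^{\tau_k} v) \to 0 \quad \text{in $m$-measure}. \]
Then $m \{ v \mid g^{\tau_k} v \text{ captures every } h \in \Fam_k \} \to 1$.
\end{lemma}

\begin{remark}
The relation $w \in W^{cs}(u)$ is $\sigma$-compact.
So the set in the conclusion is $\sigma$-compact in the first case and coanalytic in the second.
In particular it is measurable.
\end{remark}

\begin{proof}
It suffices to prove the conclusion along some subsequence of any given subsequence, so we may pass to subsequences freely.

For $u \in SX$, let $\gamma_k(u)$ be the unique element of $\Gamma$ such that
\[ v_k(u) := \gamma_k(u) \, g^{-\tau_k} u \in SF. \]
The map $v_k$ is $\Gamma$-invariant, and induces a bijection $SM \to SF$ carrying $\mu_\Lambda$ to $m$.
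Since $\vol(\partial F) = 0$, we may pass to a subsequence for which almost every $u \in \Lambda$ has the following two properties.
\begin{enumerate}
\item[(a)] $\sup_{h \in \Fam_k} e_L(h, \gamma_k(u) u) \to 0$ for every $L \in \N$.
\item[(b)] $d(\pi v_k(u), \partial F) > 1/\tau_k$ for all large $k$.
\end{enumerate}
Call such vectors \emph{good}.
By Lemma~\ref{leafwise null}, for almost every $u \in \Lambda$ the vector $u$ is good and the good vectors are dense in the leaf $W^u(u)$.
Fix such a $u$, and write $\gamma_k = \gamma_k(u)$.
We will show that $\gamma_k u = g^{\tau_k} v_k(u)$ captures every $h \in \Fam_k$ for all large $k$.
This implies the lemma.

Suppose not.
Then along a subsequence there are $h_k \in \Fam_k$ such that $u$ does not capture $h_k \circ \gamma_k$.
We may assume that the functions $h_k \circ \gamma_k - h_k(\gamma_k \pi u)$ converge locally uniformly to a $1$-Lipschitz function $h$.

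Let $w \in W^u(u)$ be good.
The distance from $g^{-\tau_k} w$ to $g^{-\tau_k} u$ is exponentially small in $\tau_k$.
So property (b) for $u$ shows that $\gamma_k(w) = \gamma_k$ for large $k$.
Property (a) for $w$ now shows that $h$ increases at unit speed along all of $c_w$.
In particular $h(c_u(t)) = t$.
Since $d(c_u(t), c_w(t)) \to 0$ as $t \to -\infty$, it follows that
\[ h(c_w(t)) = t = b_{-u}(c_w(t)) \qquad \text{for all } t \in \R. \]
The good vectors are dense in $W^u(u)$, so $h = b_{-u}$ on the open set $\Omega^u(u)$.
By Lemma~\ref{C1}, the gradients of $h_k \circ \gamma_k$ converge to $\nabla b_{-u}$ uniformly on compact subsets of $\Omega^u(u)$.
By Lemma~\ref{trap}, $u$ captures $h_k \circ \gamma_k$ for large $k$, a contradiction.
\end{proof}

We draw two consequences.
For the first, write
\[ \sigma_T(h,v) = \frac{h(c_v(T)) - h(c_v(0))}{T} \in [-1,1] \]
for the mean slope of $h$ along $c_v|_{[0,T]}$.

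\begin{corollary} \label{slope capture}
For every $\delta > 0$ there are $\epsilon > 0$ and $T_0$ with the following property.
If $T \ge T_0$, $h \in \Fam$, and $\int \sigma_T(h,v) \, dm(v) \ge 1 - \epsilon$, then there is a $\tau \in [0,T]$ such that
\[ m \{ v \mid g^\tau v \text{ captures } h \} \ge 1 - \delta. \]
\end{corollary}

\begin{proof}
Otherwise there are counterexamples $h_k$ with $T_k \to \infty$ and $\epsilon_k \to 0$.
Choose $L_k \to \infty$ such that $L_k \le T_k/4$ and $L_k \epsilon_k \to 0$.
The function $t \mapsto \int \big( t - h_k(c_v(t)) \big) \, dm(v)$ is nondecreasing, and it increases by at most $\epsilon_k T_k$ on $[0,T_k]$.
This interval contains at least $T_k/(4L_k)$ nonoverlapping intervals of length $2L_k$.
So the midpoint $\tau_k$ of one of them satisfies
\[ \int e_{L_k}(h_k, g^{\tau_k} v) \, dm(v) \le 4 L_k \epsilon_k \to 0. \]
Also $\tau_k \ge L_k \to \infty$.
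The Capture Lemma, with $\Fam_k = \{h_k\}$, gives a contradiction.
\end{proof}

\begin{theorem} \label{complete}
Let $M$ be a closed $C^\infty$ Riemannian manifold without conjugate points.
For almost every $v \in SX$ in $\Pes$ we have $\Omega^s(v) = X$, and hence
\[ W^s(v) = \{ -\nabla b_v(x) \mid b_v(x) = 0 \}. \]
\end{theorem}

\begin{proof}
Fix a component and an $R \in \N$.
Let $\tau_k = k$ and $\Fam_k = \{ d_y \mid d(o,y) \le R \}$.
For every $v$, the number
\[ e_L(d_y, g^k v) = \big( d(y, c_v(k-L)) - (k-L) \big) - \big( d(y, c_v(k+L)) - (k+L) \big) \]
tends to $b_v(y) - b_v(y) = 0$, uniformly for $d(o,y) \le R$.
By the Capture Lemma, for $m$-almost every $v$ there is a $k$ such that $g^k v$ captures all these $d_y$.
But if $\nabla d_y(p) \in W^{cs}(v)$, then flowing back for time $d(y,p)$ gives a vector of $W^{cs}(v)$ with footpoint $y$.
Thus $\Omega^s(v)$ contains the ball of radius $R$ about $o$.
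Since $R$ is arbitrary and the conclusion is $\Gamma$-invariant, the theorem follows from Lemma~\ref{local horosphere}.
\end{proof}

\section{Intersections without transversality} \label{sec:tangency}

Pesin's absolute continuity theorem concerns submanifolds transverse to the stable leaves.
We need one direction of it for the graph of a Lipschitz vector field, which may be tangent to the leaves or may touch them without crossing.
This direction follows from a comparison of the volumes of small neighborhoods.

\begin{lemma} \label{lusin}
Let $Z$ be a Lipschitz unit vector field on $X$, and let $\bar Z \colon X \to SM$ be its composition with the projection $SX \to SM$.
Let $Y \subset X$ be a $\sigma$-compact set of volume zero.
Then $W^s(v) \cap \bar Z(Y) = \varnothing$ for almost every $v \in \Pes$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is compact, and we may work in a single component $\Lambda$.
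Write $N_r$ for the open $r$-neighborhood of a set.
If $u \in N_r(Z(Y))$, then $\pi u \in N_r(Y)$ and $|u - Z(\pi u)| \le Cr$, where $C$ depends only on the Lipschitz constant of $Z$.
Since $\vol N_r(Y) \to 0$ as $r \to 0$, we obtain
\[ \mu_\Lambda \big( N_r(\bar Z(Y)) \big) = o(r^{n-1}). \]
Fix $k \in \N$.
The same estimate holds for $E = g^k \bar Z(Y)$, because $g^k$ is bi-Lipschitz and preserves $\mu_\Lambda$.
Disintegrate $\mu_\Lambda$ along the partition in (P3).
By Fatou's lemma, almost every $u \in \Lambda$ satisfies
\begin{equation} \label{fatou}
\liminf_{j \to \infty} \; j^{n-1} \mu_u \big( N_{1/j}(E) \big) = 0.
\end{equation}

Suppose $\zeta^\circ(u)$ contains a point of $E$.
For small $r$, the leafwise ball of radius $r$ about this point lies in $\zeta^\circ(u) \cap N_r(E)$.
The density of $\mu_u$ is positive and continuous, so this ball has measure at least a constant times $r^{n-1}$.
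Then \eqref{fatou} fails.

Thus for almost every $v$ and every $k \in \N$, the set $\zeta^\circ(g^k v)$ misses $g^k \bar Z(Y)$.
The last part of (P3) finishes the proof.
\end{proof}

\section{Cut points}

In this section we show that typical rays of two components, suitably translated, leave in nearly opposite directions on a large scale.
This is akin to the statistical hyperbolicity of Duchin, Leli\`evre, and Mooney \cite{dlm}.
We begin by showing that typical rays miss any given point of an asymptotic cone, other than the one they start from.

\begin{lemma} \label{avoid}
Let $\Lambda$ be a component.
For all sufficiently small $\rho > 0$,
\[ m_\Lambda \{ v \mid c_v([0,\infty)) \text{ meets } B(z, \rho \, d(o,z)) \} \to 0 \qquad \text{as } d(o,z) \to \infty. \]
\end{lemma}

\begin{proof}
Let $\lambda > 0$ be less than the least positive Lyapunov exponent of $\mu_\Lambda$.
For $v \in \Lambda$, the manifold $W^{cs}(v)$ lies in the graph of a Lipschitz vector field, so it has no nonzero vertical tangent vector.
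Hence the vertical subspace at $v$ projects injectively to $E^u(v)$ in the Oseledets splitting.
Let $J$ be a perpendicular Jacobi field along $c_v$ with $J(0) = 0$ and $|J'(0)| = 1$.
It follows, for almost every $v$, that $e^{-\lambda t} (|J(t)| + |J'(t)|) \to \infty$ uniformly in $J$.
For $t \ge 1$ we have $|J'(t)| \le \kappa |J(t)|$, by the bound on $\Hess d_{\pi v}$.
Therefore the volume density $\Theta(v,t)$ of polar coordinates about $\pi v$ is at least $e^{\lambda t}$ for all large $t$.

Let $G$ be the set of $v \in SF$ such that $\Theta(v,t) \ge e^{\lambda t}$ for all $t \ge t_0$.
By taking $t_0$ large we can make $m_\Lambda(G)$ as close to $1$ as we like.
So it is enough to estimate the measure of the set $G_z$ of $v \in G$ whose ray meets $B(z, \rho R)$, where $R = d(o,z)$.

Choose $C, a > 0$ such that every ball of radius $r$ in $X$ has volume at most $Ce^{ar}$, and assume $\rho < \min \{ 1/4, \lambda/(2a) \}$.
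For large $R$, the ray of each $v \in G_z$ spends a unit of time in $B(z, \rho R + 1)$ after time $R/2$.
So for each $x \in F$, integration in polar coordinates gives
\[ e^{\lambda R/2} \vol(G_z \cap S_x X) \le C e^{a(\rho R + 1)}. \]
Integrating over $x \in F$, we find that $m_\Lambda(G_z) \to 0$ as $R \to \infty$.
\end{proof}

Given $\eta, T > 0$, call two vectors $v, w \in SX$ \emph{$(\eta,T)$-opposite} if
\[ d(\pi v, \pi w) \le \eta T \qquad \text{and} \qquad d(c_v(T), c_w(T)) \ge (2 - \eta) T. \]

\begin{lemma} \label{opposite}
Assume $\Gamma$ is not wide.
Let $\Lambda_1, \Lambda_2$ be components, and let $\eta \in (0,1)$.
\begin{enumerate}
\item There are arbitrarily large $T$ for which one can find $\gamma \in \Gamma$ and sets $A_i \subseteq SF$ with $m_{\Lambda_i}(A_i) \ge 1 - \eta$, such that $v$ and $\gamma w$ are $(\eta,T)$-opposite for all $v \in A_1$ and $w \in A_2$.
\item For any given $v \in SX$, the same holds with $A_1$ replaced by $\{v\}$.
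\end{enumerate}
\end{lemma}

\begin{proof}
Since $X$ is quasi-isometric to $\Gamma$, there are $T_k \to \infty$ and a nonprincipal ultrafilter $\omega$ such that the geodesic space $\Cone = \lim_\omega (X, d/T_k, o)$ has a cut point.
Every point of $\Cone$ has the form $(\gamma_k o)$ with $\gamma_k \in \Gamma$.
Thus $\Cone$ is homogeneous, and every point is a cut point.
Write $o$ also for the basepoint of $\Cone$.
Note that each component of the complement of a point $z$ comes arbitrarily close to $z$.

(1)
By homogeneity we can find points $z = (z_k)$ and $o' = (\gamma_k o)$ such that $z$ separates $o$ from $o'$, and both $d(o,z)$ and $d(o',z)$ lie in $(0, \eta/2)$.
Take $\rho$ as in Lemma~\ref{avoid} for both components, and let
\begin{align*}
A_1^k &= \{ v \in SF \mid c_v([0,\infty)) \text{ misses } B(z_k, \rho \, d(o,z_k)) \}, \\
A_2^k &= \{ w \in SF \mid \gamma_k c_w([0,\infty)) \text{ misses } B(z_k, \rho \, d(\gamma_k o, z_k)) \}.
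\end{align*}
Lemma~\ref{avoid}, applied to $z_k$ and to $\gamma_k^{-1} z_k$, gives $\lim_\omega m_{\Lambda_i}(A_i^k) = 1$.

Choose any $v_k \in A_1^k$ and $w_k \in A_2^k$.
The segments $c_{v_k}([0,T_k])$ and $\gamma_k c_{w_k}([0,T_k])$ converge to geodesic segments of length $1$ in $\Cone$, running from $o$ to a point $p$ and from $o'$ to a point $q$.
Neither segment contains $z$.
So $z$ separates $p$ from $q$, and
\[ d(p,q) = d(p,z) + d(z,q) > 2 - \eta. \]
Also $d(o,o') < \eta$.
Thus $v_k$ and $\gamma_k w_k$ are $(\eta,T_k)$-opposite for $\omega$-almost every $k$.
The choice of $v_k$ and $w_k$ was arbitrary, so for $\omega$-almost every $k$ this holds for all pairs in $A_1^k \times A_2^k$.

(2)
Let $p = (c_v(T_k))$.
Take $z_k = o$, and choose $o'$ within distance $\eta/2$ of $o$, in a component of $\Cone \smallsetminus \{o\}$ that does not contain $p$.
Define $A_2^k$ as before.
Again $z$ separates $p$ from $q$, and the rest of the proof is unchanged.
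\end{proof}

The Capture Lemma allows us to send one of the two endpoints to infinity.

\begin{lemma} \label{busemann slope}
Let $\Lambda$ be a component and $\delta \in (0,1)$.
There are $\eta \in (0,\delta)$ and $T_1$ with the following property.
Let $T \ge T_1$, $v \in SX$, and $\gamma \in \Gamma$.
Suppose $v$ and $\gamma w$ are $(\eta,T)$-opposite for all $w$ in a set $A$ with $m_\Lambda(A) \ge 1 - \eta$.
Then
\[ m_\Lambda \{ w \mid \sigma_T(b_{\gamma w}, v) \ge 1 - \delta \} \ge 1 - \delta. \]
\end{lemma}

\begin{proof}
Let $\epsilon$ and $T_0$ be given by Corollary~\ref{slope capture} for $\delta/2$.
Put $\eta = \min \{ \epsilon, \delta \}/4$ and $T_1 = \max \{ T_0, 4/\delta \}$.
Replacing $v$ by $\gamma^{-1} v$, we may assume $\gamma = 1$.
Let $y = c_v(T)$.

For $w \in A$ we have $d_y(c_w(0)) \le (1+\eta) T$ and $d_y(c_w(T)) \ge (2-\eta) T$.
Hence $\sigma_T(d_y, w) \ge 1 - 2\eta$ on $A$, and $\int \sigma_T(d_y, w) \, dm_\Lambda(w) \ge 1 - 4\eta$.
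By Corollary~\ref{slope capture}, there are a $\tau \in [0,T]$ and a set of $w \in A$ of measure at least $1 - \delta$ for which $g^\tau w$ captures $d_y$.

Fix such a $w$, and a point $p$ with $d(p, c_w(\tau)) \le 1$ and $\nabla d_y(p) \in W^{cs}(w)$.
Then $b_w$ decreases at unit speed along the segment from $y$ to $p$.
Therefore
\[ b_w(y) = d_y(p) + b_w(p) \ge d_y(c_w(\tau)) - \tau - 2 \ge d_y(c_w(T)) - T - 2 \ge (1-\eta) T - 2. \]
On the other hand, $b_w(\pi v) \le d(\pi v, \pi w) \le \eta T$.
So $\sigma_T(b_w, v) \ge 1 - 2\eta - 2/T \ge 1 - \delta$.
\end{proof}

\section{Ergodicity}

Call a vector \emph{forward generic} for a probability measure $\nu$ on $SM$ if, along its forward orbit, the time average of every continuous function converges to its $\nu$-integral.
Define \emph{backward generic} similarly.
Both properties are flow-invariant.
If $v$ is forward generic for $\nu$, then so is every vector in $W^s(v)$.

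\begin{theorem} \label{ergodic}
Let $M$ be a closed $C^\infty$ Riemannian manifold without conjugate points.
Assume that $\Gamma$ is not wide and $\mu(\Pes) > 0$.
Then $\Pes$ has exactly one component, and $\mu|_\Pes$ has full support.
\end{theorem}

\begin{proof}
There are three steps.
In the first we find many geodesics joining two given components.
In the second we deduce that there is only one component.
In the third we determine its support.

\step{I}
Let $\Lambda_1, \Lambda_2$ be components, not necessarily distinct.
Write $\mu_i$ and $m_i$ for the corresponding measures on $SM$ and $SF$.
Let $\epsilon \in (0,1)$ and $T_0$ be given by Corollary~\ref{slope capture} for $\Lambda_1$ and the number $1/2$.
Put $\delta = \epsilon/5$, and let $\eta$ and $T_1$ be given by Lemma~\ref{busemann slope} for $\Lambda_2$ and $\delta$.
Now choose $T \ge \max \{ T_0, T_1 \}$, $\gamma$, $A_1$, and $A_2$ by Lemma~\ref{opposite}(1).

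Lemma~\ref{busemann slope} applies to each $v \in A_1$.
So the Borel function $(v,w) \mapsto \sigma_T(b_{\gamma w}, v)$ is at least $1 - \delta$ on a set of $(m_1 \times m_2)$-measure at least $1 - 2\delta$.
It is at least $-1$ everywhere, so its integral is at least $1 - 5\delta$.
By Fubini's theorem,
\begin{equation} \label{large slope}
\int \sigma_T(b_{\gamma w}, v) \, dm_1(v) \ge 1 - \epsilon
\end{equation}
for all $w$ in a set of positive $m_2$-measure.
By Theorem~\ref{complete} and Lemma~\ref{leafwise null}, we can choose such a $w \in \Lambda_2$ so that $\Omega^s(w) = X$ and almost every vector in the leaf $W^s(w)$ is backward generic for $\mu_2$.

Let $Z = \nabla b_{\gamma w}$, and let $\bar Z \colon X \to SM$ be as in Lemma~\ref{lusin}.
By \eqref{large slope} and Corollary~\ref{slope capture}, there is a set of $v$ of $\mu_1$-measure at least $1/2$ for which $W^{cs}(v)$ meets $\bar Z(X)$.
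Since $\bar Z(X)$ is flow-invariant, $W^s(v)$ meets it too.
Choose a compact set $K \subset SM$ of such vectors, all forward generic for $\mu_1$, with $\mu_1(K) > 0$.

\step{II}
Let $Y$ be the set of $x \in X$ such that $\bar Z(x) \in W^s(v)$ for some $v \in K$.
This set is $\sigma$-compact, being the union over $j \in \N$ of the closed sets
\[ \{ x \mid \text{there is a } v \in K \text{ with } d(g^t \bar Z(x), g^t v) \le j e^{-t/j} \text{ for all } t \ge 0 \}. \]
The stable leaf of every $v \in K$ meets $\bar Z(Y)$.
So $\vol(Y) > 0$, by Lemma~\ref{lusin}.
Note that $\bar Z(x)$ is forward generic for $\mu_1$ whenever $x \in Y$.

On the other hand, $(u,t) \mapsto c_u(t)$ is a $C^1$ map from $W^s(\gamma w) \times \R$ onto $X$, so it carries null sets to null sets.
By our choice of $w$ and Lemma~\ref{local horosphere}, the vector $-\bar Z(x)$ is backward generic for $\mu_2$ for almost every $x \in X$.
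Equivalently, $\bar Z(x)$ is forward generic for $\mu_{-\Lambda_2}$.
Taking such an $x$ in $Y$, we conclude that $\Lambda_1 = -\Lambda_2$ up to a null set.
Since $\Lambda_1$ was arbitrary, there is only one component.

\step{III}
Let $\Sigma \subseteq SM$ be the support of $\mu|_\Pes$.
It is invariant under the flow and the flip.
By Lemma~\ref{leafwise null}, we have $W^s(w) \subseteq \Sigma$ for almost every $w \in \Pes$.
By Theorem~\ref{complete}, it follows for almost every $w \in \Pes$ that $\nabla b_w(x)$ lies in $\Sigma$ for all $x \in X$.

Let $v \in SX$ and $\delta \in (0,1)$ be arbitrary.
By Lemma~\ref{opposite}(2) and Lemma~\ref{busemann slope}, there are arbitrarily large $T$ for which some Busemann function $b$ has $\sigma_T(b,v) \ge 1 - \delta$ and has all its gradient vectors in $\Sigma$.
Then
\[ \frac{1}{T} \int_0^T |g^t v - \nabla b(c_v(t))|^2 \, dt = 2 - 2\sigma_T(b,v) \le 2\delta. \]
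Hence
\[ \liminf_{T \to \infty} \frac{1}{T} \int_0^T d(g^t v, \Sigma)^2 \, dt = 0 \]
for every $v \in SM$.
By Birkhoff's theorem, $\int d(v,\Sigma)^2 \, d\mu(v) = 0$.
Since $\Sigma$ is closed, $\Sigma = SM$.
\end{proof}

The flow on the unique component is Bernoulli by (P1).
This completes the proof of the Main Theorem.

\section{Application: low dimensions} \label{sec:application}

The most familiar wide fundamental groups are those with a center.
Theorem~\ref{complete} shows that these cause no trouble.

\begin{theorem} \label{center}
Let $M$ be a closed $C^\infty$ Riemannian manifold without conjugate points.
If some finite-index subgroup of $\Gamma$ has nontrivial center, then $\mu(\Pes) = 0$.
\end{theorem}

\begin{proof}
After passing to a finite cover, we have a central element $\gamma \neq 1$ of $\Gamma$.
Its displacement function is $\Gamma$-invariant, hence bounded by some $C$.
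The Borel function
\[ \varphi(v) = \tfrac12 \, |\gamma v + \nabla b_v(\gamma \pi v)|^2 \]
is also $\Gamma$-invariant.
The derivative of $t \mapsto b_v(\gamma c_v(t)) + t$ is $\varphi(g^t v)$, and this function of $t$ is bounded in absolute value by $C$.
So $\int_0^T \varphi(g^t v) \, dt \le 2C$ for all $v$ and $T$.
By invariance of $\mu$, we get $\varphi = 0$ almost everywhere.

Theorem~\ref{complete} now shows that $\gamma v \in W^{cs}(v)$ for almost every $v \in \Pes$.
Let $v$ be such a vector whose image in $SM$ is recurrent, and choose $s$ with $\gamma v \in W^s(g^s v)$.
The function $u \mapsto d(\gamma u, g^s u)$ descends to a continuous function on $SM$, which tends to zero along the forward orbit of $v$.
By recurrence it vanishes at $v$.
Thus $c_v$ passes through $\gamma \pi v$.
Only two unit vectors at each point of $X$ have this property, so $\mu(\Pes) = 0$.
\end{proof}

\begin{proof}[Proof of the Main Corollary]
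Since $M$ is aspherical, it suffices by the Main Theorem and Theorem~\ref{center} to show that either $\Gamma$ is not wide, or $\Gamma$ has a finite-index subgroup with nontrivial center.
If $n = 2$, then $\Gamma$ is hyperbolic or virtually $\Z^2$.

Let $n = 3$.
By Minasyan and Osin \cite[Theorem 2.8]{mo}, the group $\Gamma$ is acylindrically hyperbolic, or has an infinite cyclic normal subgroup, or is virtually polycyclic.
In the first case $\Gamma$ contains a Morse element \cite{sisto}, so it is not wide \cite{dms}.
In the second case the normal subgroup is central in a subgroup of index at most two.
In the third case $\Gamma$ is virtually $\Z^2 \rtimes_A \Z$ for some $A \in \mathrm{SL}_2(\Z)$.
Every nontrivial element of $\Gamma$ translates a lift of a closed geodesic, and this lift is minimizing.
So cyclic subgroups of $\Gamma$ are undistorted, and $A$ cannot be hyperbolic.
Hence some power of $A$ fixes a nonzero vector of $\Z^2$, and this vector is central in a subgroup of finite index.
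\end{proof}

\end{document}
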